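# A dynamical characterisation of SL₂-character varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study affine log Calabi–Yau varieties with maximal boundary and a logarithmic symplectic form, assuming that the symplectic automorphisms act minimally on the dual complex at infinity. Up to quasi-étale covers, such a variety is an algebraic torus or an SL₂-character variety of a topological surface, apart from an explicit list of possible exceptions in dimensions 4, 6 and 8. The proof recovers the surface from the dynamics on valuations.

## 1. Introduction

Let $X$ be a normal complex affine variety of dimension $n=2m\geq2$ with canonical singularities. We call $X$ *log Calabi–Yau* if $X=Y\setminus D$, where $(Y,D)$ is a projective log canonical (lc) pair, $D$ is the reduced support of an effective ample divisor, and $K_Y+D\sim0$. The lc places of $(Y,D)$ form a finite cone complex $B$, the *skeleton* of $X$. The skeleton and the dual complex
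$$\mathcal D=(B\setminus0)/\mathbf R_{>0}$$
do not depend on $Y$, so $\operatorname{Aut}(X)$ acts on them (see [Li]). We say that $(X,\omega)$ is *log symplectic* if moreover $\dim\mathcal D=n-1$ and $\omega$ is a symplectic form on $X_{\rm reg}$ with logarithmic poles at infinity. An affine surface whose boundary is an anticanonical cycle is an example, with $\mathcal D$ a circle.

Abboud [Ab] proved that a smooth affine surface with a cycle of rational curves at infinity and a non-elementary automorphism group is $\mathbb G_m^2$ or a cubic of Markov type. These cubics are the character varieties of the four-holed sphere [CL]. In both cases all orbits on the circle at infinity are dense. We use this last property as the hypothesis in higher dimension.

By a *character variety* we mean the normalised variety of $\mathrm{SL}_2(\mathbf C)$-characters of a compact connected oriented surface of genus $g$ with $b$ boundary circles, where $3g-3+b\geq1$ and the boundary traces are fixed. We also allow marked points with monodromy $-I$. After tensoring with a sign character there is at most one such point, and there is none if $b>0$. A finite surjective morphism of normal varieties is *quasi-étale* if it is étale in codimension one. Two varieties are *isogenous* if they have a common quasi-étale cover.

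**Theorem A.** *Let $(X,\omega)$ be log symplectic of dimension $n$. Suppose that every orbit of $\operatorname{Aut}(X,\omega)$ in $\mathcal D$ is dense. Then $X$ is isogenous to one of the following.*

1. *The torus $\mathbb G_m^n$.*
2. *A character variety.*
3. *A variety determined by one of the wall systems of Table 1. There are four such systems for $n=4$, two one-parameter families for $n=6$, and two systems for $n=8$.*

*In particular, only (1) and (2) occur when $n\geq10$.*

**Remark 1.1.** Tori satisfy the hypothesis, because of the action of $\mathrm{Sp}_{2m}(\mathbf Z)$. So do the character varieties of closed surfaces without marked point. Indeed, they are log Calabi–Yau [AB], and Fenchel–Nielsen coordinates show that Goldman's form is logarithmic and that $\mathcal D$ is a sphere. By [MS], measured laminations define valuations, at which the Goldman bracket generically has a nondegenerate leading term. So Thurston's sphere embeds in $\mathcal D$, hence equals it, and the mapping class group acts minimally. This remark is not used below.

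We do not decide which systems of Table 1 actually occur. Those of dimension 6 are presumably related to the Arthamonov–Shakirov deformation of the genus two character variety [AS]. In dimension two, Abboud's theorem is sharper than Theorem A: it gives an isomorphism and holds in every characteristic.

The closest earlier results in higher dimension concern cluster algebras. A dense $g$-vector fan forces finite mutation type [Yu, Theorem 2.27], and quivers of finite mutation type come from surfaces, with a few exceptions [FST]. A physical counterpart is in [CV]. Theorem A assumes no cluster structure, torus chart or fibration.

### 1.1. An intersection number on the skeleton

The main step in [Ab] is that the divisor dual to each valuation of the circle at infinity has self-intersection zero. We replace it by the following statement, an intrinsic version of Thurston's intersection number and of a pants decomposition.

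**Theorem B.** *Under the hypotheses of Theorem A, suppose that $X$ is not isogenous to a torus. Then there is a nonzero, continuous, bihomogeneous, $\operatorname{Aut}(X,\omega)$-invariant function $i:B\times B\to\mathbf R_{\geq0}$ with $i(v,v)=0$ for all $v$. Moreover, $X$ has a morphism to a finite quotient of $\mathbb G_m^m$ whose general fibre is $\mathbb G_m^m$.*

### 1.2. Idea of the proof

Minimality produces a fibration of $X$, and the symplectic form produces a torus action on its fibres. This gives analogues of twist flows, whose ends are dense in $\mathcal D$. Convexity along these flows implies a reciprocity law, modelled on those of Wolpert and Kerckhoff, and this law defines $i$. As in [Ab], invariance forces $i(v,v)=0$. From this we obtain a Lagrangian fibration by tori.

We then describe the fibration in codimension one. This method comes from the study of Coulomb branches [BFN, BF], whose relation to character varieties is studied in [AlS]. The result is an arrangement of walls in a torus. The vanishing of $i(v,v)$ bounds its weights, and the arrangement breaks into pieces which are the pairs of pants of a surface.

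## 2. Valuations at infinity

Write $K=\mathbf C(X)$, $R=\mathbf C[X]$ and $\Omega=\omega^m$. The form $\Omega$ trivialises $K_Y+D$. We fix $\Gamma\subset\operatorname{Aut}(X,\omega)$ acting minimally on $\mathcal D$.

### 2.1. Logarithmic forms

A rational form is *logarithmic* if it has at most logarithmic poles along every divisor over the variety. Such forms are closed [De]. On a rationally connected variety, the residue theorem shows that a logarithmic 1-form is a sum $\sum c_k\,d\log u_k$ with the $c_k$ linearly independent over $\mathbf Q$. The zeros and poles of the $u_k$ are then poles of the form.

The log discrepancy of $\nu=c\operatorname{ord}_E$ is $A(\nu)=c(1+\operatorname{ord}_E\Omega)$. It is unchanged under finite field extensions, so the skeleton of a finite extension of $K$ is the preimage of $B$.

Suppose that a field is $V(t_1,\dots,t_r)$ and that $\Omega=d\log t_1\wedge\dots\wedge d\log t_r\wedge\Omega_V$. Its skeleton consists of the *Gauss valuations*
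$$(u,\tau):\ \sum a_\lambda t^\lambda\longmapsto\min_\lambda\big(u(a_\lambda)-\langle\lambda,\tau\rangle\big),$$
with $u$ in the skeleton of $\Omega_V$ and $\tau\in\mathbf R^r$. For a divisorial valuation $\nu$, let $\nu^\flat$ be the Gauss valuation that agrees with $\nu$ on $V$ and on the $t_j$. Computing on a product with $(\mathbf P^1)^r$ gives
$$\nu^\flat\leq\nu\ \text{ on }V[t^{\pm1}],\qquad A(\nu|_V)=A(\nu^\flat)\leq A(\nu).\tag{2.1}$$
The last inequality is strict unless $\nu=\nu^\flat$.

Let $\sigma$ be a maximal cone of $B$, and let $z_1,\dots,z_n$ be equations of the boundary at the corresponding point. Write $\omega=\sum a_{jk}\,d\log z_j\wedge d\log z_k$. The constants $a_{jk}(0)$ are double residues of $\omega$, and they define a linear symplectic form $\omega_\sigma$ on $\sigma$. Call a point of a skeleton *irrational* if it has rational rank $n$. Near such a point, rational piecewise linear functions are linear, and finite extensions induce linear isomorphisms that preserve these forms.

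### 2.2. Models

A *model* is a projective $\mathbf Q$-factorial klt variety $Y'$ birational to $X$, such that $D'=-\operatorname{div}\Omega$ is reduced and effective and every prime divisor of $Y'\setminus D'$ is a divisor of $X$. Elements of $R$ are regular on $Y'\setminus D'$. A *fibration* is a surjective morphism $Y'\to Z'$ from a model, with rationally connected general fibre.

Every finite set of rational rays of $B$ appears among the boundary divisors of a dlt modification of $(Y,D)$ [Ko, 1.38]. Such a modification is of Fano type, because $D$ supports an ample divisor. Hence it is a Mori dream space [BCHM], and the general fibres of its contractions are rationally connected [Zh].

On a dlt model, every stratum $\Sigma$ carries a dlt pair $(\Sigma,D_\Sigma)$ with $K_\Sigma+D_\Sigma\sim0$. Here $D_\Sigma$ is cut out by the other boundary components, and we count $Y'$ itself as a stratum. Each stratum contains a zero-dimensional stratum and is rationally connected; see [Ko, 4.40] and [KX, 15, 18 and 19]. Since $K_{Y'}+D'$ is Cartier, the pair has normal crossings at the codimension one points of $D'$.

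**Lemma 2.1.** *Let $Y'\to Z'$ be a fibration of a dlt model and let $\eta$ be a logarithmic 2-form on $X_{\rm reg}$. Suppose that the double residue of $\eta$ vanishes on every codimension two stratum dominating $Z'$. Then $\eta$ vanishes on the general fibre.*

*Proof.* The residue of $\eta$ along a horizontal boundary component is $\sum c_k\,d\log u_k$. The $u_k$ have no horizontal zero or pole, so they are locally constant on general fibres. Thus $\eta$ restricts without poles to a general fibre. A rationally connected klt projective variety has no nonzero reflexive 2-form [GKKP, Theorem 5.1]. ∎

Take $Z'$ to be a point. The lemma shows that the surjection from logarithmic 2-forms onto $\operatorname{Gr}^W_4H^2(X_{\rm reg},\mathbf C)$, given by double residues [De], is an isomorphism. The $\Gamma$-invariant forms therefore make up a subspace defined over $\mathbf Q$. The $m$-th power of each of them is a constant multiple of $\Omega$. After perturbing $\omega$ in this subspace, **we assume that its double residues are rational**.

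**Lemma 2.2.** *Let $\Sigma$ be a stratum of a dlt model such that $\Sigma^\circ=\Sigma\setminus D_\Sigma$ has a generically finite morphism to an affine variety. Let $h_1,\dots,h_r$ be units of $\Sigma^\circ$. Suppose that no nonzero rational lc place of $(\Sigma,D_\Sigma)$ vanishes on all of them. Then $\Sigma^\circ$ is a torus and $h:\Sigma^\circ\to\mathbb G_m^r$ is finite.*

*Proof.* The components of $D_\Sigma$ are $\mathbf Q$-Cartier. So a divisorial valuation centred in $D_\Sigma$ takes the same values on units as a nonzero monomial lc place. Hence $h$ is proper. It is generically finite, since a complete connected fibre is contracted by every morphism to an affine variety.

Every wedge of $\dim\Sigma$ of the forms $d\log h_j$ is a constant multiple of the volume form of $\Sigma$. So the image of $h$ is a translated subtorus, over which $h$ is étale in codimension one. By purity, the finite part of the Stein factorisation is étale. The birational part has a smooth target and no exceptional divisor, so it is an isomorphism. ∎

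### 2.3. Tropical functions

Fix a dlt modification of $(Y,D)$. Give $B$ the path metric in which the cones are orthants, and let $\|v\|$ be the distance to $0$. For $f\neq0$ put $\ell_f(v)=-v(f)$. Let $\mathcal C$ be the pointwise closure of
$$\{c\,\ell_f:\ c\geq0,\ f\in R\setminus0\}.$$
For $\ell\in\mathcal C$, let $\deg\ell$ be its maximum on the boundary divisors of the fixed model.

**Lemma 2.3.**

1. *Every $\ell\in\mathcal C$ is convex on the cones of every dlt model. It is $(C\deg\ell)$-Lipschitz, for a constant $C$ independent of $\ell$.*
2. *For a finite set $S\subset B(\mathbf Q)$ there are $f_1,\dots,f_p\in R$ such that every $f\in R\setminus0$ is a linear combination of monomials $g$ in the $f_j$ with $\ell_g\leq\ell_f$ on $S$.*

*Proof.* Convexity follows from the Laurent expansion of $f$ at a zero-dimensional stratum. The Lipschitz bound is of Izumi type (compare [BFJ]). Let $z_1,\dots,z_n$ be boundary equations at that stratum. The coefficients $a_j$ of the characteristic polynomial of $f$ over $\mathbf C(z)$ have degree $O(\deg\ell_f)$, as one sees by pushing forward the polar divisor. At each point of the cone, $v(f)=(v(a_j)-v(a_k))/(k-j)$ for some $j\neq k$. A continuous selection among finitely many Lipschitz functions satisfies the same Lipschitz bound. This proves (1).

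For (2), choose a dlt modification containing $S$, with boundary components $D_j$. Take homogeneous generators of the ring $\bigoplus_aH^0(\sum a_jD_j)$, where the $a_j$ range over $\mathbf Z$. This ring is finitely generated by [BCHM]. ∎

In particular $\{\ell\in\mathcal C:\deg\ell=1\}$ is compact. Also, any subset of $B$ with dense image in $\mathcal D$ contains a finite set $S_0$ such that
$$\deg\ell\leq C'\max_{S_0}\ell\qquad(\ell\in\mathcal C).\tag{2.2}$$

**Lemma 2.4.** *No nonzero point of $B$ has a bounded $\Gamma$-orbit. Finite index subgroups of $\Gamma$ act minimally on $\mathcal D$. Galois quasi-étale covers of $X$ satisfy the hypotheses of Theorem A.*

*Proof.* Let $f_j$ generate $R$. No nonzero lc place is centred on $X$, so $\max_j\ell_{f_j}\geq c\|\cdot\|$ with $c>0$. If one nonzero orbit were bounded, (2.2) would bound the degrees of all the $f_j\circ\gamma$. Then all orbits would be bounded, and those of integral points would be finite. This contradicts minimality.

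The minimal sets of a normal subgroup of finite index form a finite partition of $\mathcal D$ into closed sets. Since $\mathcal D$ is connected, there is only one.

A quasi-étale cover is compactified by normalising $Y$ in it. As $\pi_1(X_{\rm reg})$ is finitely generated, a finite index subgroup of $\Gamma$ lifts. The group of all lifts contains the deck group, so it acts minimally. ∎

## 3. Fibrations and torus actions

### 3.1. The torus of a fibration

Let $\pi:Y'\to Z'$ be a fibration with general fibre $\bar F$. Put $F=\bar F\setminus D'$ and $k=\mathbf C(Z')$. In codimension one, $\omega$ is a nondegenerate section of $\Omega^2(\log D')$. So the Hamiltonian field of an element of $k$ is regular and tangent to $D'$ over an open subset of $Z'$. The bracket of two elements of $k$ is therefore regular on the generic fibre, and lies in $k$.

The kernel of this bracket at a general point of $Z'$ gives, through $\omega^{-1}\pi^*$, the kernel of $\omega|_F$. Hence:
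$$\text{the kernel of }\omega|_F\text{ is spanned by vector fields on }\bar F\text{ tangent to }D'.\tag{3.1}$$

Let $T$ be the identity component of the automorphism group of the generic fibre of $(Y',D')$. It is linear, since the fibre is rationally connected. It contains no $\mathbb G_a$, since a variety with a nonzero logarithmic volume form contains no open cylinder. So $T$ is a torus over $k$.

Let $\tilde k$ be its splitting field and $W=\operatorname{Gal}(\tilde k/k)$. Let $N$ and $M$ be its lattices of cocharacters and characters, on which $W$ acts faithfully. Let $\tilde X$ be the normalisation of $X$ in $\tilde K=\tilde kK$, and let $\tilde B$ be the skeleton of $\tilde K$.

We have $\tilde K=V(t_1,\dots,t_r)$ and $R\subset V[t^{\pm1}]$, where $V$ is the field of $T$-invariants. The form $\omega$ is logarithmic and is regular along general orbits. So it is $T$-invariant:
$$\omega=\sum c_{jk}\,d\log t_j\wedge d\log t_k+\sum d\log t_j\wedge\eta_j+\beta,\tag{3.2}$$
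where $c_{jk}\in\mathbf Q$ and $\eta_j,\beta$ are logarithmic forms of $V$. In particular $\omega$ defines a rational alternating form on $N$.

For $\xi\in N$ put $\alpha_\xi=\iota_\xi\omega$. Let $H_\xi$ be the piecewise linear function on $\tilde B$ with $H_\xi(\operatorname{ord}_E)=-\operatorname{Res}_E\alpha_\xi$. By (3.2), it is the Hamiltonian of the flow $(u,\tau)\mapsto(u,\tau+s\xi)$. Let $v_\xi\in B$ be the image of $(0,\xi)$. The formula for Gauss valuations shows that, for $\ell\in\mathcal C$,
$$s\mapsto\ell(u,\tau+s\xi)\ \text{ is convex, with limit slopes }-\ell(v_{-\xi})\text{ and }\ell(v_\xi).\tag{3.3}$$

**Proposition 3.1.** *Either $X$ is a torus, or every unit of $X$ is constant and every $\ell\in\mathcal C$ is nonnegative.*

*Proof.* The valuations that are nonzero on some unit form an invariant open subset of $\mathcal D$. If $X$ has a nonconstant unit, this subset is all of $\mathcal D$, and $X$ is a torus by Lemma 2.2. It remains to produce a nonconstant unit when some $\ell_f$ takes a negative value. In that case minimality gives $f_1,\dots,f_p\in R\setminus0$ with
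$$\max_jv(f_j)\geq\|v\|\qquad(v\in B).\tag{3.4}$$

Consider the points $v\in B$ such that $v\leq\operatorname{ord}_E$ on $R$ for some prime divisor $E\subset X$. They form an invariant set, which is bounded by (3.4). By Lemma 2.4, the only such point is $0$.

Run a minimal model program to obtain a Mori fibre space $Y'\to Z'$. The divisor $D'$ is relatively ample. If it had a single horizontal component, every $\ell_f$ would be nonnegative at that component, contrary to (3.4). So it has two. Their restrictions to $\bar F$ are proportional in $\operatorname{Pic}(\bar F)_{\mathbf Q}$, and $F$ has a nonconstant unit $u$. Thus $T\neq1$: use (3.1) if $\omega|_F$ is degenerate, and the Hamiltonian field of $\log u$ otherwise.

If $N^W=0$, the weights of every $f\in R\setminus0$ have sum zero. Then $\ell_f(v_\xi)\geq0$, again contrary to (3.4). Choose a primitive $\xi\in N^W$. It gives $K=V'(t)$ with $R\subset V'[t^{\pm1}]$.

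Let $\nu=\operatorname{ord}_E$ for a prime divisor $E\subset X$. By (2.1), either $\nu^\flat=\nu$, or $\nu^\flat\in B$, in which case $\nu^\flat=0$. In both cases the homogeneous components of an element of $R$ are regular along $E$. So $\xi$ acts on $X$, and $\alpha_\xi$ is a nonzero logarithmic 1-form on $X_{\rm reg}$. It gives a nonconstant unit. ∎

**From now on $X$ is not isogenous to a torus.** The second alternative of Proposition 3.1 then holds for $X$ and for all its Galois quasi-étale covers.

### 3.2. Functions bounded along valuations

For a finite nonempty set $S\subset B(\mathbf Q)\setminus0$, put
$$R_S=\{f\in R:\ v(f)\geq0\text{ for all }v\in S\}.$$
This is a normal algebra, finitely generated by Lemma 2.3. The valuations of $S$ are trivial on its fraction field $k$, so $R_S=R\cap k$.

On a dlt modification containing $S$, take the Iitaka map of the sum of the boundary components outside $S$. After a small modification and a dlt modification, it becomes a fibration $\pi_S:Y'\to Z'$ with $\mathbf C(Z')=k$. Here $Y'$ is a dlt model containing all the divisors of $X$, and the fibres have positive dimension.

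**Lemma 3.2.** *Suppose that $\ell\in\mathcal C$ vanishes on $S$ and that $\ell(w)>0$ for some $w\in B(\mathbf Q)$. Then $\ell_f(w)>0$ for some $f\in R_S$. Moreover, $R_{\{v\}}\neq\mathbf C$ for every rational $v\neq0$.*

*Proof.* Apply Lemma 2.3(2) to $S\cup\{w\}$. If the first assertion fails, the generators satisfy $\ell_{f_j}(w)\leq C\sum_S\ell_{f_j}$ for some $C$. This inequality passes to monomials, then to $R$, and then to $\mathcal C$. That is a contradiction.

By Lemma 2.4 there are $f\in R$ and $\gamma_j\in\Gamma$ such that $d_j=\deg\ell_{f\circ\gamma_j}\to\infty$. Fix a nonzero integral point $v_0$. The points $\gamma_j^{-1}v_0$ have norm at least $1$, and $\ell_{f\circ\gamma_j}(\gamma_j^{-1}v_0)$ is constant. So a limit of the functions $\ell_{f\circ\gamma_j}/d_j$ has degree one and vanishes at a point of $\mathcal D$. The set of all such points is closed and invariant, hence equal to $\mathcal D$. Now apply the first assertion. ∎

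For the torus of $\pi_S$ and $\xi\in N$, put
$$L_\xi=\max_{w\in W}H_{w\xi}.$$
This is a function on $B=\tilde B/W$.

**Lemma 3.3.** *The form $\alpha_\xi$ has no pole along a divisor of $\tilde X$, and $L_\xi\in\mathcal C$.*

*Proof.* We may take $\xi$ primitive. Write $\tilde K=V'(t)$, where $V'$ is the field of $\xi$-invariants. Suppose that $\alpha_\xi$ has a pole along a divisor $\tilde E$, which is necessarily vertical, and put $\nu=\operatorname{ord}_{\tilde E}$. Since $\omega^{m-1}|_{\tilde E}\neq0$, the form $\Omega_{V'}=m\,\alpha_\xi\wedge\omega^{m-1}$ also has a pole along $\tilde E$. Thus $A(\nu|_{V'})=0$ and $\nu^\flat\in\tilde B$. But $\nu^\flat(f)=\nu(f)>0$ for some $f\in R_S$. This contradicts Proposition 3.1.

On a smooth projective $W$-equivariant variety with function field $\tilde K$, the divisors $G_w=-\operatorname{Res}\alpha_{w\xi}$ are numerically trivial. After blowing up, their maximum $G$ is locally equal to one of them. Then $G$ is nef, because each curve lies outside the support of some effective divisor $G-G_w$.

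The pushforward of $G$ to any dlt modification is $|W|\sum L_\xi(\operatorname{ord}_{D_j})D_j$. It lies in the closed movable cone of a Mori dream space, so some multiple of it has no fixed component. Hence $L_\xi$ agrees with some $c\,\ell_f$ on any prescribed finite set of rational points. Lemma 2.3(1) gives $L_\xi\in\mathcal C$. ∎

A *twist* is a nonzero cocharacter $\xi$ of the torus of some $\pi_S$ such that $\omega(\xi,N)=0$. The group $\Gamma$ permutes the twists.

**Proposition 3.4.** *If $R_S\neq\mathbf C$, then $\pi_S$ has a twist.*

*Proof.* Otherwise $T=1$, or $T\neq1$ and $\omega$ is nondegenerate on $N$.

**First case: $T=1$.** By (3.1), $F$ is symplectic and the bracket on $k$ is the inverse of a rational symplectic form $\omega_Z$. As $F$ has no logarithmic vector field, it has no logarithmic 1-form. The Hamiltonian fields of $k$ trivialise the family of pairs locally over an open subset of $Z'$. After a finite base change and shrinking, the family is therefore a product, with interior $F\times Z_1$. A logarithmic 2-form on this product has no mixed term. In particular $\omega=\omega_F+\omega_Z$, and $\omega_Z$ is logarithmic.

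Put $Z=\operatorname{Spec}R_S$. The top power of $\omega_Z$ has no zero on $Z_{\rm reg}$, since $R_S$ is closed under the bracket. It has no pole along a divisor $e$ centred on $Z$. Otherwise $F\times e$ would be an lc place that is positive on an element of $R_S$. So $Z$ is symplectic with canonical singularities. Reflexive forms on such a variety extend to its resolutions [GKKP, Theorem 1.4]. Hence the pullback of $\omega_Z$ is regular on $X_{\rm reg}$.

The endomorphism $p=\omega^{-1}\omega_Z$ of the tangent sheaf is a projector with kernel $TF$. For $\gamma\in\Gamma$, the form $\gamma^*\omega_Z$ has no mixed term, so $\gamma^*p$ commutes with $p$. The conjugates of $p$ are thus commuting projectors of an $n$-dimensional $K$-vector space, and there are finitely many of them. A finite index subgroup of $\Gamma$ then preserves $k$ and $R_S$. It preserves the common zero set in $\mathcal D$ of the $\ell_f$ with $f\in R_S$. This set is closed, nonempty and proper, which contradicts Lemma 2.4.

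**Second case: $T\neq1$ and $\omega$ is nondegenerate on $N$.** We show that $\tilde X\to X$ is quasi-étale. Suppose that it has ramification index $e>1$ over a divisor $E$, which is necessarily vertical. A generator of the inertia group has eigenvectors $\xi,\xi'\in N_{\mathbf C}$ with inverse nontrivial eigenvalues and $\omega(\xi,\xi')\neq0$.

Near a general point of $E$, choose an analytic equation $q$ of $E$ with a power in $R_S$. By Lemma 3.3, $\alpha_\xi$ and $\alpha_{\xi'}$ have local primitives
$$g=q^{a/e}g_0,\qquad g'=q^{1-a/e}g_0',\qquad 0<a<e,$$
with $g_0,g_0'$ holomorphic on $X$. Both Poisson commute with $q$. So the nonzero constant $\{g,g'\}=q\{g_0,g_0'\}$ vanishes on $E$, which is absurd.

Thus $\tilde X$ is a quasi-étale cover with a nonzero logarithmic 1-form. It has a nonconstant unit, a contradiction. ∎

## 4. Proof of Theorem B

By Lemma 3.2 and Proposition 3.4, twists exist. By minimality, their *ends* $v_\xi$ are dense in $\mathcal D$.

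### 4.1. Reciprocity

**Lemma 4.1.** *For any two twists $\xi,\xi'$ we have $L_{\xi'}(v_\xi)=L_\xi(v_{-\xi'})$. If $v_\xi$ is interior to a maximal cone $\sigma$ of a dlt model, then $L_\xi\geq\omega_\sigma(v_\xi,\cdot)$ on $\sigma$.*

*Proof.* An irrational point of $B$ has a lift to $\tilde B$ near which $H_\xi=L_\xi$. Follow the flow of $\xi$ from this lift. All the $H_{w\xi}$ are constant along the flow, since $\omega(w\xi,\xi)=0$. So at each irrational point $a$ of the image path, the velocity $\dot a$ satisfies
$$dL_\xi=\omega_\sigma(\dot a,\cdot),$$
where $\sigma$ is a maximal cone containing $a$. In the same way there is a flow line of $\xi'$ through $a$ whose velocity $\dot a'$ satisfies $dL_{\xi'}=\omega_\sigma(\dot a',\cdot)$. Hence $dL_{\xi'}(\dot a)=-dL_\xi(\dot a')$. Applying (3.3) to the second flow gives
$$-L_\xi(v_{\xi'})\leq dL_{\xi'}(\dot a)\leq L_\xi(v_{-\xi'}).$$
Let $a$ tend to the two ends of the first path. We obtain
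$$L_{\xi'}(v_\xi)\leq L_\xi(v_{-\xi'}),\qquad L_{\xi'}(v_{-\xi})\leq L_\xi(v_{\xi'}).$$
Exchanging $\xi$ and $\xi'$ in the second inequality proves the equality.

The first path is piecewise affine with finitely many breaks. If $v_\xi$ is interior to $\sigma$, the path eventually lies in $\sigma$ with velocity $v_\xi$. So $\omega_\sigma(v_\xi,\cdot)$ is a differential of the homogeneous convex function $L_\xi|_\sigma$, and it bounds this function from below. ∎

**Proposition 4.2.** *There is a continuous, bihomogeneous, $\Gamma$-invariant function $i$ on $B\times B$ such that:*

1. *$i(v_\xi,\cdot)=i(\cdot,v_{-\xi})=L_\xi$ for every twist $\xi$;*
2. *$i(a,\cdot)$ and $i(\cdot,a)$ belong to $\mathcal C$ for every $a$;*
3. *$i\geq\omega_\sigma$ on $\sigma\times\sigma$, for every maximal cone $\sigma$ of a dlt model;*
4. *$i(a,a)=0$ for every $a$.*

*Proof.* By Lemma 4.1, formula (1) defines $i$ on pairs of multiples of ends. Apply (2.2) to a finite set of ends and use reciprocity. This gives $\deg L_\xi\leq C\|v_{\pm\xi}\|$, uniformly in $\xi$. By Lemma 2.3, $i$ is Lipschitz on bounded sets, so it extends to $B\times B$. Properties (2) and (3) follow by density.

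If (4) failed, minimality would give $i(a,a)\geq c\|a\|^2$ for all $a$, with $c>0$. All orbits would then be bounded, contrary to Lemma 2.4. ∎

By (2) the function $i$ is nonnegative, and by (3) it is nonzero.

### 4.2. A Lagrangian fibration

Call $S$ *isotropic* if $i$ vanishes on $S\times S$. Singletons are isotropic.

Let $S$ be isotropic. Two applications of Lemma 3.2 show that $i(a,b)=0$ whenever $a$ and $b$ are rational and trivial on $R_S$. This applies to the horizontal boundary components of $\pi_S$. By Proposition 4.2(3) and Lemma 2.1, $\omega|_F=0$. By (3.1), $T$ has a dense orbit in the fibre. So $\bar F$ is toric and $D'|_{\bar F}$ is its toric boundary. Every nonzero $\xi\in N$ is a twist, and the points of $S$ are multiples of ends $v_\xi$.

Choose an isotropic $S$ for which $r=\dim F$ is maximal. Since $F$ is isotropic, $r\leq m$.

**Proposition 4.3.** *We have $r=m$. The field $\tilde k$ is the function field of a torus $\mathbb T$ with $R_S\subset\mathbf C[\mathbb T]\subset\mathbf C[\tilde X]$, and the $\alpha_\xi$ span the invariant 1-forms of $\mathbb T$.*

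*Proof.* A $T$-fixed point of the geometric generic fibre gives a stratum $\Sigma\subset D_1\cap\dots\cap D_r$ which is generically finite over $Z'$. The $D_j$ are distinct because the model is dlt. So a Galois element fixes this point exactly when it fixes the corresponding cocharacters $\xi_1,\dots,\xi_r$. Thus $\mathbf C(\Sigma)=\tilde k$.

Up to sign, $\alpha_{\xi_j}$ is the restriction of $\operatorname{Res}_{D_j}\omega$ to $\Sigma$. It is therefore a rational multiple of $d\log h_j$, for a unit $h_j$ of $\Sigma^\circ$. The elements of $R_S$ are regular on $\Sigma^\circ$, and they define a generically finite morphism to an affine variety.

Suppose that a nonzero rational lc place of $\Sigma$ vanishes on all the $h_j$. A Gauss extension of it gives $b\in B(\mathbf Q)$, nontrivial on $R_S$, with $L_\xi(b)=0$ for all $\xi\in N$. Then $S\cup\{b\}$ is isotropic and has larger fibres. This contradicts the choice of $S$.

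By Lemma 2.2, $\mathbb T=\Sigma^\circ$ is a torus which is finite over $\mathbb G_m^r$. Hence $2m-r\leq r$, and $r=m$. Finally, the $h_j$ are units of $\tilde X$ by Lemma 3.3. ∎

The group $W$ permutes the $\alpha_\xi$, so it acts on the variety $\mathbb T$. Its linear part is its action on $N_{\mathbf Q}$. The generic fibre of $X\to\mathbb T/W$ is normal and affine, and agrees in codimension one with a $T$-torsor. So it is that torsor. This proves Theorem B.

## 5. A normal form

### 5.1. The monodromy

**Proposition 5.1.** *Every $w\in W$ satisfies $w^2=1$.*

*Proof.* Identify $\tilde B$ with $M_{\mathbf R}\times N_{\mathbf R}$, with coordinates $(y,\tau)$ such that $H_\xi=\langle y,\xi\rangle$. Then $w(y,\tau)=(wy,w\tau+O(|y|))$. By (3.2), the tropical form at an irrational point pairs $(y,\tau)$ and $(y',\tau')$ to
$$\langle y',\tau\rangle-\langle y,\tau'\rangle+O(|y||y'|).$$

Rescale $S$ to be integral, and take the generators $f_j$ of Lemma 2.3(2). Choose $\Delta\in\mathbf C[\mathbb T]\setminus0$ such that all the $\Delta f_j$ are Laurent polynomials on $\mathbb T\times T$. A monomial in the expansion of $f\in R$ has at most $d=\sum_S\ell_f$ factors outside $R_S$. So $\Delta^df$ is a Laurent polynomial. It follows that $\ell+(\sum_S\ell)\ell_\Delta$ is convex on $\tilde B$ for every $\ell\in\mathcal C$.

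Take $\ell=i(a,\cdot)$ with $a=(y,\tau)$ irrational. Then $\sum_S\ell=O(|y|)$ by Proposition 4.2(1). Parts (3) and (4) of that proposition give a supporting linear form for $\ell$ near $a$, and $\ell_\Delta$ is linear near $a$. By convexity,
$$i\big(a,(y',\tau')\big)\geq\langle y',\tau\rangle-\langle y,\tau'\rangle-C|y||y'|$$
on all of $\tilde B$. The left side vanishes at $(y',\tau')=wa$. Hence $\langle wy-w^{-1}y,\tau\rangle\leq C'|y|^2$. By density this holds for all $y$ and $\tau$, so $w=w^{-1}$. ∎

### 5.2. Vertical divisors

We isolate the properties obtained so far, because we shall also use them for character varieties. A normal affine variety $X$, with a 2-form $\omega$ that is symplectic in codimension one, is *fibred* if it has a morphism to $\mathbb T/W$ with the following properties.

- $\mathbb T$ is a torus of dimension $m$, and $W$ is a finite group of exponent two acting on the variety $\mathbb T$.
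- The generic fibre is a torsor under an $m$-dimensional torus $T$ with splitting field $\tilde k=\mathbf C(\mathbb T)$.
- $\omega=\sum d\log t_j\wedge\alpha_j+\beta$, where the $\alpha_j$ are a basis of invariant forms on $\mathbb T$ with rational residues, and $\beta$ is a rational form on $\mathbb T$.
- No nonconstant function on $\mathbb T/W$ is a unit of $X$.

**Lemma 5.2.** *Let $X$ be fibred, let $\tilde E$ be a vertical prime divisor of $\tilde X$, and put $\nu=\operatorname{ord}_{\tilde E}$.*

1. *We have $\nu|_{\tilde k}=\operatorname{ord}_e$ for a prime divisor $e\subset\mathbb T$. Every $e$ occurs.*
2. *If $\tilde E$ is unramified over $X$, then $\nu=\nu^\flat$. Otherwise a reflection $s\in W$ fixes $e$ pointwise. Rescale the $t_j$ so that $\nu(t_j)=0$, and put $r=t^\lambda$, where $\lambda$ is primitive and $s\lambda=-\lambda$. Then $\tilde E$ is obtained by blowing up, in $\mathbb T\times T$, a component of $\{r^2=r\,s(r)\}\subset e\times T$.*
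3. *Two valuations $\nu^\flat$ over the same $e$ differ by a cocharacter $\mu$ with $\alpha_\mu|_e=0$. In particular, they all lie on a line.*
4. *If one divisor over $e$ is ramified, then all of them are, and they have the same $\nu^\flat$.*

*Proof.* Inertia groups are cyclic, so the ramification index, which equals $A(\nu)$, is $1$ or $2$. Also $A(\nu^\flat)=A(\nu|_{\tilde k})\geq1$, since $\nu|_{\tilde k}$ is centred on $\mathbb T$. In the unramified case, (2.1) gives $\nu=\nu^\flat$. In the ramified case $\nu\neq\nu^\flat$, because the inertia element $s$ acts nontrivially on $M$, hence on the residue field of $\nu^\flat$. So $A(\nu^\flat)=1$ in both cases, which gives $\nu|_{\tilde k}=\operatorname{ord}_e$. If some $e$ did not occur, the norm of its equation would be a unit of $X$. This proves (1).

An exceptional divisor of log discrepancy $2$ over a smooth variety comes from blowing up a centre of codimension two. In the ramified case this centre and $e$ are fixed pointwise by $s$. Thus $s$ is a reflection and $r=s(r)$ on the centre. Since $r\,s(r)\in\tilde k$, this proves (2).

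In coordinates with $\nu(t_j)=0$, the form $\beta$ is regular along $\tilde E$, and hence along $e$. Let $q$ be an equation of $e$. Changing from one such system of coordinates to another changes $\beta$ by $\pm\,d\log q\wedge\alpha_\mu$, up to a form regular along $e$. This proves (3).

In (4), $s$ reverses the line of (3), and it fixes $\nu^\flat$ for every ramified $\nu$. So these $\nu^\flat$ coincide. If some $\nu'$ over $e$ were unramified, we would have $\nu^\flat\geq\min(\nu',s\nu')\geq0$ on $\mathbf C[\tilde X]$. Regular functions would then be constant on the fibres of the exceptional divisor $\tilde E$. This is impossible because $\tilde X$ is affine. ∎

Call $e$ a *mirror* if the divisors over it are ramified. A mirror is *simple* or *double* according as one or both geometric branches of $r^2=r\,s(r)$ are blown up. For any other $e$, let $\pm\mu_e\in N$ be the difference of the two extreme valuations over $e$. Call $e$ a *wall* if $\mu_e\neq0$. There are finitely many walls, and they are translated subtori by (3).

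Return to the variety of Theorem A. Let $W_0$ be generated by the reflections of the mirrors. The cover $\tilde X/W_0\to X$ is quasi-étale, so it has only constant units. Therefore $N^{W_0}=0$. Since $W$ is abelian of exponent two, it follows that $W=W_0=\{\pm1\}^m$. Let $s_1,\dots,s_m$ be its reflections, with primitive $(-1)$-eigenvectors $\xi_j\in N$ and $\lambda_j\in M$.

Lift the mirrors to the universal cover $\mathbf C^m$ of $\mathbb T$. Their reflections generate a product $\Pi$ of $m$ infinite dihedral groups. It is normal of finite index in the group of all lifts of $W$. The normalised pullback of $X$ to $\mathbf C^m/\Pi\simeq\mathbf A^m$ is quasi-étale over $X$, since $\Pi$ contains all the inertia elements. We replace $X$ by this cover. Then
$$\mathbb T=\mathbb G_m^m,\qquad s_j\text{ inverts }h_j\text{ and fixes the other }h_k,\qquad\text{the mirrors are the }\{h_j=\pm1\}.\tag{5.1}$$
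Put $x_j=h_j+h_j^{-1}$.

The finite group $\bigcap_j\ker\lambda_j\subset T$ commutes with $W$ and preserves all the divisors of Lemma 5.2. So it acts on $X$. It preserves $\Omega$, so the quotient map is quasi-étale. On the quotient, the $\lambda_j$ are a basis of $M$.

If both mirrors $h_j=\pm1$ are double, we can also divide by $t^{\lambda_j}\mapsto-t^{\lambda_j}$. This makes both mirrors simple and doubles the $j$-th coordinate of every $\mu_e$. We obtain a fibred variety $X^\sharp$ satisfying (5.1), with $M=\bigoplus\mathbf Z\lambda_j$, and with at most one double mirror for each $j$. We say that it is *in normal form*.

By equivariance, $\alpha_{\xi_j}=d_j\,d\log h_j$. We choose the signs so that $d_j>0$. Write each wall as $e=\{h^{\chi_e}=c_e\}$ with $\chi_e$ primitive, in such a way that $(d_j\mu_{e,j})_j$ is a positive multiple of $\chi_e$. The *wall system* consists of the triples $(\mu_e,\chi_e,c_e)$ and the set of double mirrors.

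**Proposition 5.3.** *A fibred variety in normal form is determined up to isomorphism by its wall system.*

*Proof.* Since $\mathbf C[\mathbb T]$ is factorial, there is $r_j\in\tilde k\,t^{\lambda_j}$ such that the minimum of the $\nu^\flat(r_j)$ over each $e$ is zero. It is unique up to a unit of $\mathbb T$.

For $k\neq j$, the unit $s_k(r_j)/r_j$ equals $1$ on both mirrors $h_k=\pm1$, because $s_k$ is the inertia element there. So it is an even power of $h_k$. After multiplying $r_j$ by a monomial in $h$, we have
$$s_k(r_j)=r_j\ \ (k\neq j),\qquad r_j\,s_j(r_j)=F_j\in\mathbf C[x_1,\dots,x_m],\qquad\operatorname{div}_{\mathbb T}F_j=\sum_e|\mu_{e,j}|\,e.\tag{5.2}$$
The two extreme valuations over $e$ take the values $\max(0,\pm\mu_{e,j})$ on $r_j$.

At a simple mirror $h_j=\epsilon$, the chosen branch is preserved by $W$. So it is given by a square root of $F_j|_{x_j=2\epsilon}$ which is a polynomial in the other $x_k$. Multiplying $r_j$ by a constant normalises $F_j$. Multiplying it by $\pm1$ or $\pm h_j$ changes the signs of the two square roots independently.

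Thus the wall system determines the field $\mathbf C(h,r)$, the action of $W$, and the valuations that cut out the coordinate ring inside $\mathbf C(h)[r^{\pm1}]^W$. ∎

### 5.3. Constraints on the walls

Let $\delta_j\in\{0,1\}$ be the number of double mirrors among $h_j=\pm1$. The *support* of a wall is the set of $j$ with $\chi_{e,j}\neq0$.

**Proposition 5.4.** *The wall system of $X^\sharp$ has the following properties.*

1. *For every $j$ we have $\sum_e\mu_{e,j}\chi_{e,j}+2\delta_j=8$.*
2. *If $h_j=\epsilon$ is simple, then $F_j|_{x_j=2\epsilon}$ is a square in $\mathbf C[x_k:k\neq j]$.*
3. *The system is connected: there is no nontrivial partition $J\sqcup J'$ of the indices such that each support lies in one part.*

*Proof.* Part (2) was seen above. Part (1) says that $\deg_{x_j}F_j=4-\delta_j$. In its proof we drop the index $j$ from $h,r,s,x,F$ and $\delta$.

*Upper bound.* On the original variety, choose a rational point $a=(y,\tau)$ with $\langle y,\xi_j\rangle>0$ and $\langle y,\xi_k\rangle=0$ for $k\neq j$. The function $i(a,\cdot)$ vanishes at $a$ and at the $v_{\pm\xi_k}$ for $k\neq j$. It is positive at $v_{\xi_j}$. Lemma 3.2 gives a regular function $f$ for which $\ell_f$ has the same properties. Pull $f$ back to the cover and take its norm to $X^\sharp$. Translations act trivially on the skeleton, so we obtain a regular function
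$$f=br^d+\dots+s(br^d),\qquad d>0,\qquad\ell_f(a)=0.$$

View $b$ as a rational function of $h$ over the field of the other $h_k$. Its poles in $\mathbb G_m$ lie at $h=\pm1$. Let $p$ be the largest pole order of a coefficient of $f$ at $h=\epsilon$. The restriction of $(h-\epsilon)^pf$ to $h=\epsilon$ is a nonzero Laurent polynomial in $r$ of width at most $2d$. It vanishes to order at least $p$ on each blown-up branch. So $p\leq2d$ at a simple mirror and $p\leq d$ at a double mirror. Hence
$$\deg_h(b\,s(b))\geq-d(4-\delta).$$
Since $a$ is a Gauss valuation and $\ell_f(a)=0$, the product $b\,s(b)F^d$ of the two extreme terms has degree at most $0$ in $h$. Thus $\deg_xF\leq4-\delta$.

*Lower bound.* Let $b$ now be the product of the factors $h-\epsilon$ over the double mirrors. The function $br+s(br)$ vanishes over the double mirrors. On the chosen branch of a simple mirror, it is a polynomial in the other $x_k$. So there is $c\in\mathbf C[x_1,\dots,x_m]$, of degree at most one in $x$, such that
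$$\varphi=\frac{br+s(br)-c}{x^2-4}$$
is regular on $X^\sharp$. Here we use that $x\mp2$ has simple zeros on $X^\sharp$. Take the Gauss extension $a$ of $-\deg_h$ at which $br$ and $s(br)$ have the same value. Then
$$0\leq\ell_\varphi(a)\leq\max\Big(\frac{\deg_xF+\delta}{2},\,1\Big)-2,$$
and so $\deg_xF\geq4-\delta$.

*Connectedness.* Suppose that there is such a partition. Each condition that defines the coordinate ring in Proposition 5.3 then involves only one group of variables. Hence $\mathbf C[X^\sharp]=R_J\otimes R_{J'}$. An element of $R_J$ that is bounded on the skeleton of the first factor is bounded on $B$, so it is constant. We can therefore choose a finite set $S$ in that skeleton such that $R_S$ is the algebraic closure of $R_{J'}$ in $R$.

The general fibre $F$ of $\pi_S$ is symplectic. By Proposition 3.4 it has a nonzero logarithmic 1-form $\alpha_\xi|_F$, and so it has a nonconstant unit. This unit has the form $a(h)t^\lambda$, so some power of it is a nonconstant unit of $R_J\subset R$. This is a contradiction. ∎

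## 6. Proof of Theorem A

### 6.1. Classification of wall systems

Split the walls into $W$-orbits. Write an orbit as $[\mu;\chi;c]$, listing the positive entries of $\mu$ and $\chi$ on its support, and omit $c$ when $c=1$. If $\mu$ is $q$ times a primitive vector, count the orbit as $q$ copies of the orbit with that primitive vector.

Call an orbit *special* if $c=\pm1$. If its support has $k$ elements, it has $2^{k-1}$ walls when it is special and $2^k$ walls otherwise. Its *weight* at $j$ is this number times $\mu_j\chi_j$. A double mirror has weight $2$. By Proposition 5.4(1), the total weight at each index is $8$.

We use four kinds of *blocks*.

- **(P₃)** An orbit $[1,1,1;1,1,1;\pm1]$. Its weights are $4,4,4$.
- **(P₂)** An orbit $[1,1;1,1;c]$, taken twice if $c=\pm1$. Its weights are $4,4$.
- **(P₁)** Two items at one index, each an orbit $[1;1;c]$ or a double mirror. The weight is $4$.
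- **(H)** An orbit $[2,1;2,1;\epsilon]$ with $\epsilon=\pm1$, together with the double mirror $h=\epsilon$ at its second index. The weights are $8,4$.

A block (P₃) or (P₂) may be *stretched* at some of its indices $j$. This means doubling either $\mu_j$ or $\chi_j$, so that the weight at $j$ becomes $8$.

**Table 1.** The exceptional wall systems, where $c\neq\pm1$.

| | $n$ | Orbits | Double mirrors |
|---|---|---|---|
| E1 | 4 | $[1,1;2,1]$ and $[1,2;1,1]$ | $h_1=-1$, $h_2=1$ |
| E2 | 4 | $[1,1;3,1]$ and $[1,3;1,1]$ | none |
| E3 | 4 | $[2,3;2,1]$ | $h_2=1$ |
| E4 | 4 | $[2,1;2,3]$ | $h_2=1$ |
| E5 | 6 | $[1,1,1;1,1,1;c]$ | none |
| E6 | 6 | $[2,1;2,1]$ on $(1,3)$ and $(2,3)$; $[1;1;c]$ at $3$ | $h_3=1$ |
| E7 | 8 | $[1,1,1,1;1,1,1,1]$ | none |
| E8 | 8 | $[2,1;2,1]$ on $(1,4)$, $(2,4)$ and $(3,4)$ | $h_4=1$ |

**Proposition 6.1.** *Up to permutations and sign changes of the $h_j$, the wall system of $X^\sharp$ is in Table 1 or is a union of blocks, possibly stretched.*

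*Proof.* The weight bound gives $k\leq4$. By connectedness, an orbit with $k=4$ gives E7, and a non-special orbit with $k=3$ gives E5. A special orbit with $k=3$, or a non-special orbit with $k=2$, is a possibly stretched block.

It remains to study the special orbits with a given two-element support, say $\{1,2\}$. The ratio
$$\rho=\frac{\chi_1\mu_2}{\mu_1\chi_2}=\frac{d_1}{d_2}$$
is the same for all of them. For $\epsilon\in\{\pm1\}^2$, let $\pi_j(\epsilon)\in\mathbf Z/2$ be the sum of the $\mu_j$ over those orbits with $\epsilon^\chi=c$. By (5.2), $\pi_1(\epsilon)$ is the parity of the order of $F_1|_{x_1=2\epsilon_1}$ along $x_2=2\epsilon_2$. So Proposition 5.4(2) gives
$$\pi_j(\epsilon)=0\quad\text{whenever }h_j=\epsilon_j\text{ is simple}.\tag{6.1}$$
Each index has a simple mirror. Summing (6.1) over the other sign shows that $\sum\mu_1\chi_2$ and $\sum\mu_2\chi_1$ are even.

Two equal orbits form a possibly stretched block (P₂), and they do not affect these parities. Remove all such pairs.

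*Suppose that one orbit remains.* The parities, primitivity and the weight bound give $\mu_1=\chi_1=2$, after exchanging the indices if necessary. Then $(\mu_2,\chi_2)$ is $(1,1)$, $(3,1)$ or $(1,3)$. By (6.1), the mirror $h_2=c$ is double. We obtain (H), E3 or E4.

*Suppose that at least two orbits remain.* Then $\mu_j\chi_j\leq3$ for each of them, and one of them has $\mu_1\chi_1+\mu_2\chi_2\leq4$. After exchanging the indices if necessary, $\rho\in\{1,2,3,4\}$. The possible pairs $[\mu;\chi]$ are
$$[1,1;\rho,1]\ \text{ and }\ [1,\rho;1,1]\quad(\rho\leq3),\qquad\qquad[1,2;2,1]\quad(\rho=4).$$
All of these have $\mu_1\chi_2=1$, so the number of orbits is even. Four orbits would force $\rho=1$, for which only two distinct special orbits exist. So there are exactly two.

They cannot differ only in the sign of $c$, since then $\pi_1\equiv1$. Hence they are $[1,1;\rho,1;c]$ and $[1,\rho;1,1;c']$, with $\rho=2$ or $3$. If $\rho=2$, then (6.1) forces the mirrors $h_1=-cc'$ and $h_2=c$ to be double, and we obtain E1. If $\rho=3$, it forces $c=c'$, and we obtain E2.

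Finally, two or three orbits of type (H) may share their second index, and hence their double mirror. This gives E6 or E8. Otherwise the blocks found so far are disjoint, with weights $4$ or $8$. The remaining items have weight $2$, and they pair off into blocks (P₁). ∎

### 6.2. The surface

Suppose that the system is a union of blocks. Take a pair of pants for each block, with one boundary circle labelled by each of its indices. For (H), two circles carry the first index. The other circles are *free*, and we assign traces to them as follows.

- For (P₂), the free circle has eigenvalue $c$.
- For (P₁) with items at $h=c$ and $h=c'$, the two free circles have eigenvalues whose product is $c$ and whose quotient is $c'$.

For (P₃) or (H) with sign $-1$, add a marked point with monodromy $-I$. At a stretched index $j$, add a pair of pants with one circle labelled $j$ and two free circles. Their traces are $(0,0)$ if $\mu_j$ was doubled, and $(2,-2)$ if $\chi_j$ was doubled.

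Each label now occurs twice. Gluing along the labels gives a connected surface with a pants decomposition by $m$ curves. Let $X'$ be its character variety. The following proposition completes the proof of Theorem A.

**Proposition 6.2.** *The varieties $X'$ and $X^\sharp$ are isogenous.*

*Proof.* The variety $X'$ is irreducible of dimension $2m$ (see [Wh], and [Hi] for closed surfaces with a marked point). Goldman's form is symplectic at irreducible representations with non-central boundary monodromy [Go1, GHJW]. The other characters form a set of codimension at least two. Indeed, the reducible ones have dimension at most $2g\leq2m-2$, and those with a central boundary monodromy come from a surface with one boundary circle fewer.

The traces $x_j=h_j+h_j^{-1}$ of the pants curves define a morphism $X'\to\mathbf A^m$. A representation of a pair of pants can be chosen with arbitrary boundary traces and non-central boundary monodromies, so this morphism is surjective. Its generic fibre is a torsor under the torus of twist flows, whose Hamiltonians are the $\log h_j$ [Go1]. So $X'$ is fibred, with $W=\{\pm1\}^m$.

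Let $Q_j$ be the surface over $\mathbf C(x_k:k\neq j)$ whose functions are those of $X'$ with weights in $\mathbf Z\lambda_j$. By Lemma 5.2, the walls and mirrors can be read on the $Q_j$. Over a wall $e\neq\{h_j=\pm1\}$ with equation $q$ and with $j$ in its support, $Q_j$ has the local equation $rr'=q^{|\mu_{e,j}|}$. The fibre over $x_j=\pm2$ is reduced exactly at a mirror. It then has one or two geometric components, according as the mirror is simple or double.

Restrict representations to the four-holed sphere or one-holed torus around the $j$-th curve. For general values of the other $x_k$, this restriction is surjective, and its general fibres are the orbits of the other twists. So $Q_j$ is the Fricke cubic of that subsurface [Go2]:
$$x^2+y^2+z^2+xyz=\theta_1x+\theta_2y+\theta_3z+\theta_4,\qquad x=x_j.$$
As a conic in $(y,z)$, it has discriminant
$$P(x)=(x^2-4)(x^2-\theta_1x-\theta_4)+\theta_2^2+\theta_3^2-\theta_2\theta_3x.$$
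Away from $x=\pm2$, its local equation is $rr'=P$. Over $x=\pm2$, the fibre is a parabola, two lines or a double line, according as $P$ vanishes to order $0$, $1$ or at least $2$.

For a four-holed sphere with boundary traces $a_1,a_2$ on one side of the curve and $a_3,a_4$ on the other, we have
$$\theta_1=a_1a_2+a_3a_4,\quad\theta_2=a_1a_4+a_2a_3,\quad\theta_3=a_1a_3+a_2a_4,\quad\theta_4=4-\sum a_k^2-a_1a_2a_3a_4.$$
Hence
$$P=\kappa_{a_1,a_2}\,\kappa_{a_3,a_4},\qquad\kappa_{a,b}(x)=x^2-abx+a^2+b^2-4.$$
For a one-holed torus with boundary trace $a$, we have $P=(x^2-4)(x^2-2-a)$. A marked point changes the sign of one trace in its pair of pants.

If $a=u+u^{-1}$ and $b=v+v^{-1}$, the zeros of $\kappa_{a,b}$ are $h=u^{\pm1}v^{\pm1}$. This gives exactly the blocks (P₃), (P₂) and (P₁).

For (H), the second index receives the factor
$$\kappa_{a,\epsilon a}=(x-2\epsilon)(x+2\epsilon-\epsilon a^2).$$
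The first index has two double mirrors. Dividing by the corresponding translation gives the block (H). In the same way, $\kappa_{0,0}=x^2-4$ gives two double mirrors, and the quotient doubles $\mu_j$.

Finally, let $(a_1,a_2)=(2,-2)$. With $w=y-z+a_3-a_4$, the cubic becomes
$$w^2+(x+2)(yz+x+2-a_3a_4)=0.$$
The fibre over $x=-2$ is double. By Lemma 5.2, $x+2$ vanishes to order two along each divisor of $X'$ over $x=-2$. So adjoining $\zeta=\sqrt{x+2}$ gives a quasi-étale cover. Put $w=\zeta w'$. The fibre over $\zeta=0$ is then the smooth conic $w'^2+(z+a_4)(z-a_3)=0$, so no new wall appears. The new mirrors $\zeta=\pm2$ are simple, and $\chi_j$ is doubled on the existing walls.

After these covers and the quotients of §5.2, $X'$ is in normal form and has the same wall system as $X^\sharp$. Proposition 5.3 concludes the proof. ∎
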